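\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sech}{sech}

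\begin{document}
\title[Activated Aging for Glauber Dynamics]{Activated Aging for the Glauber Dynamics of the $p$-Spin Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aging on exponentially long time scales is known for trap models, for the Random Hopping Time dynamics of mean field spin glasses, and for the Metropolis dynamics of the Random Energy Model. We prove it for the Glauber dynamics of the Ising $p$-spin model, for every $p\geq3$. The system of $N$ spins is quenched from equilibrium slightly above the dynamical temperature to slightly below it. Consider an age $t\le e^{bN}$ that is typical on the logarithmic scale. Uniformly in $N$, the overlap with the configuration at time $t$ survives a further time $\theta t$ with positive probability if $\theta$ is small, and is lost if $\theta$ is large. Thus the correlation time is proportional to the age. The proof does not locate the traps and uses no clock process.
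\end{abstract}
\maketitle

\section{Introduction}

A glass keeps a record of when it was cooled: the time it needs to forget its present state is comparable to its age. This is called {\it aging}. Mean field spin glasses are the standard microscopic models in which one tries to derive it.

Bouchaud's explanation \cite{Bou92} is that the system moves between traps, that the trap occupied at time $t$ has a lifetime of order $t$, and that each escape erases the past. {\it Trap models} build this picture into the transition rates. They are time changes of a simple random walk, and their analysis reduces to a limit theorem for the clock process. Ben Arous and \v{C}ern\'y \cite{BC08} gave general conditions for a stable limit, which leads to the arcsine law, and G\"un \cite{G13} did the same for an extremal limit. For spin glasses the trap model is called the Random Hopping Time dynamics. Its aging was proved for the Random Energy Model (REM) in \cite{BBG03,BC08,G13} and for correlated models in \cite{BBC08,BG13,BG12,BGS13}.

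The purpose of this theory is to describe the Glauber dynamics, whose trajectory feels the landscape. For the REM, aging of such dynamics was proved in \cite{MM15,CW17,Gay19}. There the energies are independent and a trap is a single configuration. In the $p$-spin model with, say, $p=3$, a trap contains exponentially many configurations and the saddles between traps are not known. Numerical evidence for trap-like behavior is discussed in \cite{SC19}. The aging of the spherical model with $p=2$ \cite{BDG01} and the critical quench of the Sherrington--Kirkpatrick model \cite{OAI26} are understood, but neither involves extensive barriers.

Our goal is to prove activated aging for the Glauber dynamics of the Ising $p$-spin model with any $p\geq3$. Let $\beta_d$ be the dynamical inverse temperature predicted by Kirkpatrick and Thirumalai \cite{KT87}. Start from equilibrium at $\beta_d-\ep$ and run the heat-bath dynamics $X$ at $\beta_d+\ep$, where $\ep$ is small and fixed. With $R$ the overlap and $J$ the disorder, consider the two-time correlation function
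\begin{equation}\label{Pi}
\Pi_N(t,s)=\pp\big(|R(X_t,X_{t+s})|\geq q\;\big|\;J\big)
\end{equation}
for a suitable constant $q=q(\ep)>0$. Theorem \ref{main} shows that $\Pi_N(t,\theta t)$ is bounded away from zero for small $\theta$ and tends to zero as $\theta\to\infty$, uniformly in large $N$. This holds for most disorders and for most ages in a window of the form $[1,e^{bN}]$. We do not identify the limit of $\Pi_N$ with the arcsine law, and we do not treat deep quenches.

Let us describe the mechanism. The initial law is a liquid: it satisfies a Poincar\'e inequality, and its density with respect to the new Gibbs measure is at most $e^{O(\ep^2)N}$. The new Gibbs measure has barriers of order $\ep^{3/2}N$, which is much more than $\ep^2N$. So a small amount of entropy is released over a long range of $\log t$, and at most ages the release is slow. A short spectral argument shows that at such ages memory is lost after a time of order $t$. The harder half is to show that it is not lost sooner. At age $t$ the system is confined to an exponentially small part of the Gibbs measure. We prove that such confinement forces the overlap to persist (Proposition \ref{slow}). The idea is to move a configuration together with the spike it plants in the disorder, and to apply the logarithmic Sobolev inequality of the hypercube to this motion.

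The two facts about equilibrium used above belong to the predicted picture of the dynamical transition, which is surveyed in \cite{KW26}. Shattering was proved for large $p$ in \cite{GJK25,ElA26} and for spherical models in \cite{EMS25}; see also \cite{AES25}. Weak Poincar\'e inequalities for spherical models were proved in \cite{HMRW25} up to the stochastic localization threshold. We need both facts arbitrarily close to $\beta_d$ and for every $p$, so we prove the required forms here. We borrow several ideas. These are the use of planting and of the Franz--Parisi potential \cite{FP95,EMS25}, Guerra's interpolation \cite{Gue03}, the stochastic stability perturbation \cite{AC98}, and the observation that a reversible chain is locally stationary at most times \cite{LMRRW24}.

In Section \ref{sec2} we give two conditions under which a reversible chain loses its memory on the scale of its age. In Section \ref{sec3} we add two conditions on the spin glass and prove aging. In Section \ref{sec4} we verify all four conditions near $\beta_d$.

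\section{Loss of memory on the scale of the age}\label{sec2}

Let $X$ be a continuous time Markov chain on a finite set, reversible with respect to a positive probability measure $\pi$. Write $L$, $P_t$ and $\cE(f)=-\ip{f,Lf}_\pi$ for its generator, semigroup and Dirichlet form. Functions may take values in a Euclidean space. Let $\nu=u_0\pi$ be the law of $X_0$ and $\nu_t=u_t\pi$ the law of $X_t$, so that $u_t=P_tu_0$.

The first condition bounds the initial density.

\medskip
\noindent{\bf Condition A:} $u_0\leq e^{D}$.
\medskip

The second says that the chain connects the support of $\nu$ in time $t_0$.

\medskip
\noindent{\bf Condition B:} $\Var_\nu(f)\leq t_0\,\cE(f)$ for all $f$.
\medskip

Put
\[
\Lambda(t)=\nu(u_t)=\pi(u_{t/2}^2),\qquad U(t)=\int_0^t\Lambda(r)\,dr .
\]
The function $\Lambda$ is non-increasing, with values in $[1,e^D]$. We call an age $t\geq t_0$ {\it regular} if
\begin{equation}\label{reg}
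|\log\Lambda(t')-\log\Lambda(t)|\leq\tfrac14|\log t'-\log t|\qquad\text{for all }t'>0 .
\end{equation}

\begin{theorem}\label{forget}
Assume Conditions A and B. The set of values of $\log t$ for which \eqref{reg} fails has Lebesgue measure at most $8D$. If $t$ is regular, $\theta\geq1$ and $|\chi|\leq1$, then
\begin{equation}
\nu_t\big(\,|P_{\theta t}\chi-\nu_{t+\theta t}(\chi)|\,\big)\leq12\,\theta^{-1/4}.
\end{equation}
\end{theorem}

The proof rests on the fact that a function of small energy is almost constant on the part of the space that has been reached.

\begin{lemma}\label{basic}
For all $t>0$, all $f$ and all real $g$,
\begin{gather}
\cE(P_tf)\leq\pi(|f|^2)/t,\qquad \cE(u_t)\leq\Lambda(t)/t,\label{b1}\\
|\nu_t(g)-\nu(g)|\leq\sqrt{U(t)\cE(g)},\qquad
\nu_t\big(|f-\nu(f)|\big)\leq\big(\sqrt{t_0}+\sqrt{U(t)}\big)\sqrt{\cE(f)}.\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
The spectral theorem gives $\cE(P_tf)\leq\pi(|f|^2)/(2et)$. Since $u_t=P_{t/2}u_{t/2}$, this proves \eqref{b1}. Let $w=\int_0^tu_r\,dr$. Then $\nu_t(g)-\nu(g)=-\cE(w,g)$ and $\cE(w)=\ip{w,u_0-u_t}_\pi\leq U(t)$. This gives the first bound in \eqref{b2}. For the second, take $g=|f-\nu(f)|$, note that $\cE(g)\leq\cE(f)$, and use Condition B.
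\end{proof}

If $t$ is regular then $U(\kappa t)\leq\frac43\kappa^{3/4}t\Lambda(t)$ for $\kappa\le1$. In particular
\begin{equation}\label{b3}
\nu_t\big(|f-\nu(f)|\big)\leq3\sqrt{t\Lambda(t)\cE(f)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{forget}]
As a function of $\log t$, $\log\Lambda$ is monotone with total variation at most $D$. By the rising sun lemma, the points at which \eqref{reg} fails for some $t'>t$ have measure at most $4D$. The same holds for $t'<t$.

Now let $t$ be regular, $s=\theta t$ and $S=\theta^2t$. Then $\Lambda(S)\geq\theta^{-1/2}\Lambda(t)$ and $U(t+s)\leq\frac73s\Lambda(t)$. Put $h=\min(1,u_S/\Lambda(S))$. We have $1-h\leq|u_S-\nu(u_S)|/\Lambda(S)$, so Lemma \ref{basic} gives
\[
\nu_t\big(|P_s((1-h)\chi)|\big)\leq\nu_{t+s}(1-h)\leq3\sqrt{\frac{s\Lambda(t)}{S\Lambda(S)}}\leq3\theta^{-1/4}.
\]
Also $\cE(P_s(h\chi))\leq\pi(h)/s\leq1/(s\Lambda(S))$. By \eqref{b3}, $P_s(h\chi)$ is within $3\theta^{-1/4}$ of a constant in $L^1(\nu_t)$. Hence $P_s\chi$ is within $6\theta^{-1/4}$ of a constant, and within twice that of its mean.
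\end{proof}

\section{Aging}\label{sec3}

We now introduce the spin glass. Fix $p\geq3$ and let $\Sigma=\{-1,1\}^N$. For $x,y\in\Sigma$ put
\[
\hat x=x/\sqrt N,\qquad R(x,y)=\ip{\hat x,\hat y},\qquad \Phi(x)=\sqrt N\,\hat x^{\otimes p}.
\]
Under $\pp$ the disorder $J$ is a standard Gaussian vector in $(\mathbb R^N)^{\otimes p}$. The Hamiltonian $H(x)=\ip{J,\Phi(x)}$ has covariance $NR(x,y)^p$. At inverse temperature $\lambda$ let
\[
W_\lambda(x)=2^{-N}e^{\lambda H(x)-\lambda^2N/2},\qquad Z_\lambda=\sum_xW_\lambda(x),\qquad\pi_\lambda=W_\lambda/Z_\lambda .
\]
We drop the index when $\lambda=\beta$, and we regard $W$ as a measure on $\Sigma$. In the Glauber dynamics $X$, each spin is resampled at rate one from its conditional law under $\pi$. We use the unnormalized Dirichlet form
\[
\cD(f)=Z\cE(f)=\sum_{\{x,y\}\text{ edge}}\frac{W(x)W(y)}{W(x)+W(y)}\,|f(x)-f(y)|^2 .
\]
The initial law is $\pi_{\beta_0}$ with $\beta_0<\beta$, and $\Pi_N$ is defined by \eqref{Pi}.

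Under the {\it planted law} $\hP_\lambda$, the configuration $x$ is uniform and $J=J_0+\lambda\Phi(x)$, with $J_0$ an independent standard Gaussian vector. Equivalently, $\hE_\lambda F(x,J)=\E\sum_xW_\lambda(x)F(x,J)$. These laws are invariant under sign changes and permutations of the coordinates; we refer to this as symmetry.

Fix $\beta_*<\beta_1$ and assume $\beta\leq\beta_*$. The first additional condition is replica symmetry.

\medskip
\noindent{\bf Condition 1:} $\hE_{\beta_1}\log Z_{\beta_1}=o(N)$.
\medskip

The second says that equilibrium states have a long life. It involves a constant $b>0$.

\medskip
\noindent{\bf Condition 2:} With $s=e^{2bN}$ and $M(x)=\sum_yP_s(x,y)\hat y$,
\[
\liminf_{N\to\infty}\hP\big(|M(x)|\geq1/4\big)>0 .
\]

The logarithmic density of a set $\cT\subset[1,e^{bN}]$ is $(bN)^{-1}\int_{\cT}dt/t$.

\begin{theorem}\label{aging}
For every $\eta>0$ there is $c=c(\eta,p,\beta_*,\beta_1)>0$ with the following property. Assume Conditions 1 and 2. Assume that, with probability tending to one, $\pi_{\beta_0}$ is within $o(1)$ in total variation of a law $\nu$ satisfying Conditions A and B with $D=\log t_0=\Delta N$. Let the positive constants $b,\Delta,q$ satisfy
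\begin{equation}\label{scales}
b\leq c,\qquad\Delta\leq c\min(b,q),\qquad q^{p-1}\leq cb^2 .
\end{equation}
Then there are deterministic sets $\cT_N\subset[1,e^{bN}]$, of logarithmic density at least $1-\eta$, such that the following holds. For every $\eta'>0$ there is $\theta_1$ such that, for all sequences $t_N\in\cT_N$,
\[
\liminf_{N\to\infty}\pp\Big(\inf_{\theta\leq cb^4}\Pi_N(t_N,\theta t_N)\geq cb^4\ \text{ and }\ \sup_{\theta\geq\theta_1}\Pi_N(t_N,\theta t_N)\leq\eta'\Big)\geq1-\eta .
\]
\end{theorem}

The rest of this section proves Theorem \ref{aging}. Constants $C,c$ may change from line to line. Unless stated otherwise they depend only on $p,\beta_*,\beta_1$. We begin with some tools.

Write $x^i$ for $x$ with spin $i$ flipped, $\partial_if(x)=x_i(f(x)-f(x^i))/2$, and $\nabla$ for the gradient in $J$. Let $\cK$ be the set of $J$ such that, for all $x$,
\[
|H(x)|\leq K_0N,\qquad|\partial H(x)|\leq K_0\sqrt N,\qquad\|(\partial_i\partial_jH(x))_{ij}\|_{\rm op}\leq K_0 .
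\]
Tested against unit vectors, these three quantities are Gaussian with variances $O(N)$, $O(1)$ and $O(1/N)$. By a union bound over nets, we can choose $K_0$ so that $\cK^c$ has probability at most $e^{-10N}$ under $\pp$ and, by Cauchy--Schwarz, under each $\hP_\lambda$ with $\lambda\le\beta_1$. On $\cK$, multilinear interpolation gives $|H(x)-H(y)|\leq K_0\sqrt N|x-y|$.

Let $A(x)=\sum_i\partial_i\Phi(x)\otimes\partial_i\Phi(x)$. For every probability measure $\mu$ on $\Sigma$,
\begin{equation}\label{Abound}
\|\mu(A)\|_{\rm op}\leq C\big(\mu^{\otimes2}(R^{2p-2})\big)^{1/2}+C/N .
\end{equation}
Indeed, $\Phi(x^i)-\Phi(x)=\sum_{S\neq\emptyset}(-2x_i)^{|S|}N^{(1-|S|)/2}E_{S,i}$, where the product tensor $E_{S,i}$ has $e_i$ in the positions $S\subset\{1,\dots,p\}$ and $\hat x$ elsewhere. For fixed $S$ these tensors are orthonormal, so the terms with $|S|\geq2$ contribute $C/N$. For $|S|=1$, the operator $\mu(\sum_iE_{S,i}\otimes E_{S,i})$ has the same norm as the second moment matrix of $\hat x^{\otimes(p-1)}$. Bounding this by the Hilbert--Schmidt norm gives \eqref{Abound}. In particular $\|A(x)\|_{\rm op}\leq C$.

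A {\it $\rho$-step} from $J$ is $J'=\rho J+\sqrt{1-\rho^2}J''$, with $J''$ an independent standard Gaussian vector. The pair $(J,J')$ is exchangeable. Primes denote objects built from $J'$. For $J\in\cK$ and $f$ not depending on $J''$,
\begin{equation}\label{step}
\E[W'_\lambda(x)|J]\leq e^{C(1-\rho)N}W_\lambda(x),\qquad\E[\cD'(f)|J]\leq e^{C(1-\rho)N}\cD(f).
\end{equation}
The first bound is a Gaussian integral, and the second follows because $uv/(u+v)$ is increasing and concave. Borell's reverse hypercontractive inequality \cite{Bor82} implies that, for $[0,1]$-valued $f$ and $g$,
\begin{equation}\label{borell}
\E[f(J)g(J')]\geq(\E f\cdot\E g)^{1/(1-\rho)} .
\end{equation}
We also use \eqref{borell} after translating $J$ and $J'$ by a vector of length at most $C\sqrt N$. The translated step has a density with respect to the $\rho$-step, with second moment at most $e^{C(1-\rho)N}$. So from any starting point, for $0\le g\le1$,
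\begin{equation}\label{recenter}
\E_{\rm translated}[g]\leq e^{C(1-\rho)N}\big(\E_{\rho\text{-step}}[g]\big)^{1/2}.
\end{equation}

We first draw two consequences of Condition 1.

\begin{lemma}\label{RS}
(i) For $\lambda\leq\beta_1$, $N^{-1}\log Z_\lambda\to0$ in probability.

(ii) For every $r>0$ there is $c(r)>0$ such that $\E[Z_\lambda\,\pi_\lambda^{\otimes2}(|R|\geq r)]\leq e^{-c(r)N}$ for large $N$ and all $\lambda\leq\beta_*$.
\end{lemma}

\begin{proof}
The quantity $\hE_\lambda\log Z_\lambda$ is the relative entropy of the planted law of $J$ with respect to $\pp$. By data processing it is monotone in $\lambda$, hence $o(N)$ for $\lambda\leq\beta_1$. The function $\log Z_\lambda$ is $C\sqrt N$-Lipschitz in $J$. By the entropy inequality, its means under $\pp$ and under $\hP_{\lambda'}$ differ by $o(N)$ for all $\lambda'\le\beta_1$. Taking $\lambda'=\lambda$ shows that all these means are $o(N)$. Gaussian concentration gives (i). Together with symmetry it also gives $|\log Z_\lambda(J_0+\lambda'\Phi(x))|\leq\kappa N$ outside an event of probability $e^{-c\kappa^2N}$, for each $\kappa>0$.

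The expectation in (ii) equals $\hE_\lambda\,\pi_\lambda(|R(x,\cdot)|\geq r)$. Under $\hP_\lambda$,
\[
\pi_\lambda\big(e^{\lambda(\beta_1-\lambda)NR(x,\cdot)^p}\big)=\frac{Z_\lambda(J_0+\beta_1\Phi(x))}{Z_\lambda(J_0+\lambda\Phi(x))},
\]
which is at most $e^{2\kappa N}$ outside an exponentially unlikely event. This handles $R^p\geq r^p$ when $\lambda\geq1/2$. If $\lambda<1/2$ or $u^p<0$, we use instead $\hE_\lambda W_\lambda(R(x,\cdot)=u)\leq e^{-Nu^2/2+\lambda^2Nu^p}\leq e^{-Nu^2/4}$ and the lower bound on $Z_\lambda$.
\end{proof}

The next lemma says that a tilt of exponential size $\delta$ creates overlaps of order $\delta$ only. The simpler bound $\sqrt\delta$ would not suffice when $p=3$.

\begin{lemma}\label{overlap}
There are $C,\delta_0>0$ such that the following holds for $0<\delta\leq\delta_0$. Let $\Q$ be a law of $(x,J)$ with density at most $e^{\delta N}$ with respect to $\hP_\lambda$, where $\lambda\leq\beta_*$. Let $x'$ be a conditionally independent copy of $x$ given $J$. Then $\Q(|R(x,x')|>C\delta)\to0$, uniformly in $\Q$ and $\lambda$.
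\end{lemma}

\begin{proof}
Let $m$ be the density of $J$ under $\Q$ with respect to $\pp$. We have $m\geq e^{-\delta N}\max(1,Z_\lambda)$ outside an event of $\Q$-probability $2e^{-\delta N}$, which we discard. The conditional law of $x$ is at most $e^{\delta N}W_\lambda/m$. So an event $B$ concerning $n$ copies has probability at most $e^{2n\delta N}\E W_\lambda^{\otimes n}(B)$, and also at most $e^{2n\delta N}\E[Z_\lambda\pi_\lambda^{\otimes n}(B)]$.

Take $n=2$ and $r_0=\min(1,1/(4\beta_*^2))$. For small $\delta_0$, the second bound and Lemma \ref{RS} exclude $|R|\geq r_0$. For $|u|\leq r_0$ we have $\E W_\lambda^{\otimes2}(R=u)\leq e^{-Nu^2/4}$. Hence $|R|\leq r:=5\sqrt\delta$ with probability tending to one.

Now take $n=\lfloor c_1/\delta\rfloor$. Let $O$ be the overlap matrix with its diagonal set to zero, and $\|O\|$ its Frobenius norm. Under the uniform law, a given value of $O$ with $\|O\|\geq1$ has probability at most $e^{-c_2N\|O\|}$, with $c_2$ universal. This is Bernstein's inequality, since a centered quadratic form in independent signs with unit Frobenius norm is uniformly subexponential. If all entries of $O$ are bounded by $r$, the Gaussian expectation multiplies this probability by
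\[
\exp\Big(\frac{\lambda^2N}2\sum_{k,l}O_{kl}^p\Big)\leq\exp\big(\beta_*^2Nnr^2\|O\|/2\big).
\]
There are polynomially many values of $O$. So for small $c_1$ we have $\|O\|<1$ with probability tending to one. By exchangeability,
\begin{equation}\label{R2}
\E_\Q R(x,x')^2\leq(C_1\delta)^2+o(1).
\end{equation}

Finally, let $P$ be the projection on the top $k$ eigenvectors of $\E_\Q[\hat x\otimes\hat x|J]$. This matrix has trace one, so $\E_\Q\ip{\hat x,(1-P)\hat x'}^2\leq1/k$. It remains to show that $|P\hat x|^2\leq12C_1\delta$ with probability tending to one, for fixed $k$. If not, a finite $\frac12$-net gives a unit vector $w(J)$ such that $\ip{w,\hat x}\geq\sqrt{3C_1\delta}$ with probability bounded below along a subsequence. Conditioning on this event gives a law with density at most $e^{2\delta N}$ and mean overlap at least $3C_1\delta$. This contradicts \eqref{R2}.
\end{proof}

We come to the main estimate. It shows that a set which the dynamics leaves slowly, and on which the overlap decays quickly, cannot have a Gibbs weight $e^{-\delta N}$ with small positive $\delta$. In the next two propositions $J'$ is a $\rho$-step from $J$ with $\rho=1-1/N$, and $f'=f(\cdot,J')$.

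\begin{proposition}\label{slow}
For every $K\geq1$ there are $C_K,\delta_K>0$ such that the following holds. Let $t\geq e^{N^{2/3}}$, $\omega\leq1$ and $v=e^{-\delta N}$, where $\delta=\delta(N)\leq\delta_K$ is bounded below by a positive constant. Let $f(x,J)\in[0,1]$ vanish for $J\notin\cK$, and suppose that
\begin{itemize}
\item[(a)] $\E[W(f)+t\cD(f)]\leq Kv$, and $W(f)\leq N^2v$ for every $J$;
\item[(b)] $\E W(ff')\geq v/K$;
\item[(c)] $\E\sum_{x,y}W(x)f(x)P_s(x,y)\one\{|R(x,y)|\geq q\}\leq\omega v$ for some $s=s(J)\leq\omega t$.
\end{itemize}
Then $\delta\leq C_K(q^{p-1}+\sqrt\omega)+o(1)$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $K$. We take $\delta_K\leq1$.

{\it Step 1: smoothing.} Let $\bar f(x,J)=\E[f'(x)|J]$. Gaussian integration by parts and Bessel's inequality give
\[
|\nabla\bar f(x)|^2\leq N,\qquad|\nabla\bar f(x)-\nabla\bar f(y)|^2\leq N\,\E[(f'(x)-f'(y))^2|J].
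\]
Let $\kappa=1/(4K^2)$. By (a) and (b), $v/K\leq\hE f\bar f\leq2\kappa Kv+\hP(\bar f\geq2\kappa)$. By \eqref{step} with $J$ and $J'$ exchanged, $\hE\bar f\leq Cv$ and $\E\cD(f')\leq Cv/t$. Therefore
\[
cv\leq\hP(\bar f\geq2\kappa)\leq\hP(\bar f>\kappa)\leq Cv .
\]
Put $G=v^{-1/2}(\bar f-\kappa)_+^2$ and $T=\nabla G$. Then
\begin{equation}\label{GT}
c\leq\hE G^2\leq C,\qquad|T|^2\leq\frac{4N}v\one\{\bar f>\kappa\},\qquad\E\cD(G)\leq\frac Ct,\qquad\E\cD(T)\leq\frac{CN}t .
\end{equation}
In particular $\hE|T|^2\leq CN$. Let $\Q$ be the probability measure proportional to $G^2\hP$. Its density is at most $C/v$, and its support has $\hP$-measure at most $Cv$. Hence
\begin{equation}\label{KLlow}
\KL(\Q\|\hP)\geq\delta N-C .
\end{equation}
We split this entropy into that of $J_0$ and that of $x$ given $J_0$.

{\it Step 2: the entropy of $J_0$.} For $\lambda\in[0,\beta]$ let $m_\lambda$ be the density of $J_\lambda=J_0+\lambda\Phi(x)$ under $\Q$ with respect to $\pp$. Put $k(\lambda)=\E\,m_\lambda\log m_\lambda$ and $w_\lambda=\E_\Q[\Phi(x)|J_\lambda]$. The density $m_\lambda(J)$ is proportional to $\sum_xW_\lambda(x)G(x,J+(\beta-\lambda)\Phi(x))^2$, so
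\[
\nabla\log m_\lambda=\lambda w_\lambda+2\E_\Q[T/G\,|\,J_\lambda].
\]
The law of $J_\lambda$ moves with velocity $w_\lambda$. Therefore
\[
k'(\lambda)=\E_\Q\ip{\nabla\log m_\lambda,w_\lambda}\geq-C\sqrt N\big(\E_\Q|w_\lambda|^2\big)^{1/2}.
\]
(To justify the differentiation, add a constant to $G^2$ and let it tend to zero.) Now $\E_\Q|w_\lambda|^2/N$ is the mean of $R^p$ for two copies of $x$ given $J_\lambda$. By Lemma \ref{overlap} it is at most $(C\delta)^p+o(1)$.

At the endpoint we have $m_\beta\leq Cv^{-1}\E[W(f')|J]$. Given $J'\in\cK$, each ratio $W(x)/W'(x)$ has a bounded second moment. So (a) gives $k(\beta)\leq\log\E m_\beta^2\leq C\log N$. We conclude that
\begin{equation}\label{KL0}
k(0)\leq C\delta^{p/2}N+o(N).
\end{equation}

{\it Step 3: the entropy of $x$ given $J_0$.} For fixed $J_0$, apply the logarithmic Sobolev inequality of the hypercube \cite{Gro75} to $x\mapsto G(x,J_0+\beta\Phi(x))$. With $J=J_0+\beta\Phi(x)$ and $J^i=J_0+\beta\Phi(x^i)$, it gives
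\[
\KL(\Q\|\hP)-k(0)\leq C\sum_i\hE\Big[\big(G(x^i,J^i)-G(x,J^i)\big)^2+\big(G(x,J^i)-G(x,J)\big)^2\Big].
\]
Below, disorders outside $\cK$ contribute $o(1)$, because $v\geq e^{-N}$. On $\cK$ the weight $W(x)$ is at most $e^{C\sqrt N}$ times the conductance of any edge at $x$. Since $(x^i,J^i)$ has law $\hP$, the first terms add up to at most $e^{C\sqrt N}\E\cD(G)+o(1)=o(1)$.

For the second terms, integrate $T$ along the segment from $J$ to $J^i$. For $\alpha\in[0,1]$, the joint density of $x$ and $(1-\alpha)J+\alpha J^i$, with respect to counting measure times $\pp$, is at most $CW(x)^{1-\alpha}W(x^i)^\alpha$. So these terms add up to at most
\[
C\,\E\sum_{x,i}\big(W(x)+W(x^i)\big)\ip{T(x),\partial_i\Phi(x)}^2 .
\]
In the part with $W(x^i)$ we replace $T(x)$ by $T(x^i)$. This costs a factor $2$ and an error $e^{C\sqrt N}\E\cD(T)=o(1)$. As $\partial_i\Phi(x^i)=\partial_i\Phi(x)$, we obtain
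\begin{equation}\label{KL1}
\KL(\Q\|\hP)-k(0)\leq C\,\E\big[\one_{\cK}(J)\,W(\ip{T,AT})\big]+o(1).
\end{equation}

{\it Step 4: averaging along the dynamics.} Let $J\in\cK$ and $\bar f(x)>\kappa$. Then $\E[f'(x)^2|J]\geq\kappa^2$, and $\log(W'(x)/W(x))$ is Gaussian with bounded mean and variance. Hence $W(x)\leq C\E[W'(x)f'(x)^2|J]$. Put $Y(x)=f'(x)T(x,J)$. Then
\[
\E\big[\one_\cK(J)W(\ip{T,AT})\big]\leq C\,\E\big[\one_\cK(J)W'(\ip{Y,AY})\big],\qquad\E\big[\one_\cK(J)\cD'(Y)\big]\leq CN/t ,
\]
where the second bound follows from (a), \eqref{step} and \eqref{GT}.

Let $P=P'_{s/2}$ with $s=s(J')$. For any $g$ we have $\sum_{x,y}W'(x)P(x,y)|g(x)-g(y)|^2\leq s\cD'(g)$. Since $W'$ is stationary for $P$,
\begin{align*}
W'(\ip{Y,AY})&=\sum_{x,y}W'(x)P(x,y)\ip{Y(y),A(y)Y(y)}\\
&\leq\frac{CN}v\,W'\big(f'^2\|PA\|_{\rm op}\big)+Cs\cD'(Y).
\end{align*}
Let $e(x)$ be the probability that two independent samples from $P(x,\cdot)$ have $|R|\geq q$. By \eqref{Abound}, $\|PA\|_{\rm op}\leq C(q^{p-1}+\sqrt{e}+1/N)$. To estimate $e$, let $y$ be the first sample and use $f'(x)^2\leq2f'(y)+2(f'(x)-f'(y))^2$. By reversibility the two samples are the ends of a stationary path of duration $s$. So (a) and (c) give $\E W'(f'^2e)\leq C\omega v$.

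By Cauchy--Schwarz, the right side of \eqref{KL1} is at most $CN(q^{p-1}+\sqrt\omega)+O(1)$. Together with \eqref{KLlow} and \eqref{KL0}, this gives
\[
\delta\leq C\big(\delta^{p/2}+q^{p-1}+\sqrt\omega\big)+o(1).
\]
As $p\geq3$, the first term on the right is absorbed when $\delta_K$ is small.
\end{proof}

We apply Proposition \ref{slow} to the set reached at age $t\in[e^{2\Delta N},e^{bN}]$. Call $J$ {\it good} if $J\in\cK$, $Z\geq e^{-\Delta N}$, and the law $\nu$ of Theorem \ref{aging} exists. This has probability tending to one. For good $J$ we use the notation of Section \ref{sec2} and put
\[
f_0=\min\big(1,u_t/\Lambda(t)\big),\qquad V=Z/\Lambda(t).
\]
By \eqref{b1} and Condition B,
\begin{equation}\label{f0}
Wf_0\leq V\nu_t\ \text{ pointwise},\qquad t\cD(f_0)\leq V,\qquad\nu(1-f_0)\leq\sqrt{t_0/t}=o(1).
\end{equation}

\begin{proposition}\label{build}
Let $\Omega$ be a set of good disorders for which $t$ is regular, with $\pp(\Omega)\geq\eta/2$. There is $K=K(\eta)$ such that for large $N$ one can find $I\subset\Omega$ and $v\geq e^{-3\Delta N}$ with these properties: $f=\one_I(J)f_0$ satisfies (a) and (b), and $\E[V\one_I]\leq2v$.
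\end{proposition}

\begin{proof}
Constants in this proof may depend on $\eta$. The $\rho$-step is a positive semidefinite operator, so $\pp(J,J'\in\Omega)\geq\eta^2/4$. By exchangeability, at least half of this probability lies on $\{V'\leq V\}$. We may further require
\[
W(f_0')+t\cD(f_0')\leq CV',\qquad\nu(1-f_0')=o(1),
\]
and keep an event $\cB$ of probability at least $\eta^2/16$. The first requirement follows from \eqref{step}, \eqref{f0} and Markov's inequality. For the second, note that $\pi'_{\beta_0}(1-f_0')=o(1)$. By \eqref{step}, $W_{\beta_0}(1-f_0')/Z'_{\beta_0}$ tends to zero in probability and $Z'_{\beta_0}/Z_{\beta_0}$ is tight, on $\{J,J'\in\Omega\}$.

On $\cB$, the function $g=f_0f_0'$ satisfies $\nu(g)=1-o(1)$ and $t\cE(g)\leq C/\Lambda(t)$. By \eqref{b2} and regularity, $\nu_{\kappa t}(g)\geq1/2$ for a small constant $\kappa$. By Cauchy--Schwarz,
\[
\pi(g)\geq\pi(g^2)\geq\frac1{4\Lambda(2\kappa t)}\geq\frac{\kappa^{1/4}}{4\Lambda(t)} .
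\]
So on $\cB$ we have $W(f_0f_0')\geq cV$, and consequently $cV\leq V'\leq V$.

Let $I_j=\Omega\cap\{c2^j\leq V<2^{j+1}\}$ and $\cB_j=\cB\cap\{2^j\leq V<2^{j+1}\}$. On $\cB_j$ both $J$ and $J'$ lie in $I_j$. We have $\sum_j\pp(I_j)\leq C$. Only $O(N)$ of the $\cB_j$ are non-empty, because $e^{-2\Delta N}\leq V\leq e^{CN}$. Hence some $j$ satisfies $\pp(\cB_j)\geq c\max(\pp(I_j),1/N)$. Take $I=I_j$ and $v=2^j\pp(I_j)$. The stated properties follow from \eqref{f0}.
\end{proof}

Condition 2 ensures that the set reached is exponentially small.

\begin{lemma}\label{deficit}
If $b$ is small, the number $v=e^{-\delta N}$ of Proposition \ref{build} satisfies $\delta\geq cb^2$ for large $N$.
\end{lemma}

\begin{proof}
Let $S=\{(x,J):J\in\cK,\ |M(x)|\geq1/4\}$. Take $x$ uniform and a pair $(J,J')$ with correlation $\rho=1-\kappa$, translated by $\beta\Phi(x)$. By Condition 2 and symmetry, the conditional probability of $S$ given $x$ is at least a constant $c_0>0$. Also $\hE f\geq v/K$ by (b). So \eqref{borell} and Jensen's inequality show that the mean of $f(x,J')\one_S(x,J)$ is at least $(c_0v/K)^{1/\kappa}$.

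For an upper bound, we split according to whether $|M(x)-\nu'(M)|>1/16$, where $M$ is built from $J$. By \eqref{b1}, $\cD(M)\leq Ze^{-2bN}$. For an untranslated pair, \eqref{f0}, \eqref{b3} and \eqref{step} give
\[
\E\big[\one_\cK(J)W'\big(f'\,|M-\nu'(M)|\big)\big]\leq3\,\E\big[\one_\cK(J)\sqrt{Z't\cD'(M)}\big]\leq3e^{C\kappa N-bN/2}.
\]
By \eqref{recenter} for the step from $J'$, the first part is at most $Ce^{C\kappa N-bN/4}$.

Next, for any vector $w$, two points of the set $B_w=\{|M|\geq1/4,\ |M-w|\leq1/16\}$ satisfy $\ip{M(x),M(y)}\geq1/20$. Independent copies of the dynamics started from them have $R\geq1/40$ at time $e^{2bN}$ with probability at least $1/40$. By stationarity, $\pi(B_w)^2\leq40\,\pi^{\otimes2}(R\geq1/40)$. By Lemma \ref{RS}, and \eqref{recenter} for the step from $J$, the second part is at most $Ce^{C\kappa N-cN}$.

For small $b$ we obtain $\delta/\kappa\geq b/4-C\kappa-o(1)$. Take $\kappa$ to be a small multiple of $b$.
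\end{proof}

\begin{proof}[Proof of Theorem \ref{aging}]
In this proof $c$ is the constant of the theorem, still to be chosen. Let $\cT_N$ be the set of $t\in[e^{2\Delta N},e^{bN}]$ with $\pp(J\text{ is good},\ t\text{ is not regular})\leq\eta/4$. By Theorem \ref{forget} and Fubini's theorem, its complement has logarithmic density at most $(2+32/\eta)\Delta/b\leq\eta$. Fix $t=t_N\in\cT_N$. Starting from $\nu$ instead of $\pi_{\beta_0}$ changes $\Pi_N$ by $o(1)$.

For the upper bound, let $k$ be even and $\chi(x)=\hat x^{\otimes k}$. For good $J$, every $\nu_{t'}$ is at most $e^{2\Delta N}W$. Apply Lemma \ref{overlap} with a nearly maximizing time $t'(J)$. It shows that $\sup_{t'}|\nu_{t'}(\chi)|^2\leq(C\Delta)^k+o(1)$ in probability, and $C\Delta\leq q/2$ by \eqref{scales}. If $t$ is regular, Markov's inequality and Theorem \ref{forget} give, uniformly in $\theta\geq1$,
\[
\Pi_N(t,\theta t)\leq2^{-k}+12q^{-k}\theta^{-1/4}+o(1).
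\]
Choose $k$ and then $\theta_1$ large.

For the lower bound, let $\Omega$ be the set of good $J$ for which $t$ is regular and $\Pi_N(t,\theta t)<cb^4$ for some $\theta=\theta(J)\leq cb^4$. Suppose that $\pp(\Omega)\geq\eta/2$ along a subsequence. Proposition \ref{build} gives $f$ and $v=e^{-\delta N}$ satisfying (a) and (b). By \eqref{f0}, (c) holds with $s=\theta t$ and $\omega=3cb^4$. By Lemma \ref{deficit}, $c'b^2\leq\delta\leq3\Delta\leq\delta_K$, where $c'$ and $K$ do not depend on $c$. Proposition \ref{slow} now gives $c'b^2\leq C_K(c+\sqrt{3c})b^2$, which is false for small $c$. So $\pp(\Omega)<\eta/2$ for large $N$, and the theorem follows.
\end{proof}

\section{Aging for the $p$-spin model}\label{sec4}

Let $\zeta$ be a standard Gaussian variable and $\psi(\gamma)=\E\tanh(\gamma+\sqrt\gamma\zeta)$. This is an increasing bijection from $[0,\infty)$ to $[0,1)$. The dynamical inverse temperature is defined by
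\begin{equation}\label{betad}
\beta_d^2=\min_{0<r<1}\frac{\psi^{-1}(r)}{pr^{p-1}} .
\end{equation}
Thus $\beta_d$ is the smallest $\beta$ for which $r=\psi(p\beta^2r^{p-1})$ has a positive solution. The following theorem is our main result.

\begin{theorem}\label{main}
Let $p\geq3$. There is $b_p>0$, and for every $\eta>0$ there are $c,\ep_0>0$, such that the following holds for $0<\ep<\ep_0$. Start the Glauber dynamics at $\beta=\beta_d+\ep$ from $\pi_{\beta_0}$, where $\beta_d-\ep\leq\beta_0<\beta_d$. Define $\Pi_N$ by \eqref{Pi} with $q=\ep^{7/4}$. Then there are deterministic sets
\[
\cT_N\subset\big[1,\exp(b_p\ep^{3/2}N)\big]
\]
of logarithmic density at least $1-\eta$ with the following property. For every $\eta'>0$ there is $\theta_1<\infty$ such that, for all sequences $t_N\in\cT_N$,
\begin{equation}
\liminf_{N\to\infty}\pp\Big(\inf_{\theta\leq c\ep^6}\Pi_N(t_N,\theta t_N)\geq c\ep^6\ \text{ and }\ \sup_{\theta\geq\theta_1}\Pi_N(t_N,\theta t_N)\leq\eta'\Big)\geq1-\eta .
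\end{equation}
\end{theorem}

\begin{remark}
For $\eta'<c\ep^6$, the lag at which the correlation falls below $\eta'$ lies between two constant multiples of the age, while the age ranges over an exponentially long window. This is the scaling of Bouchaud's model. At these ages it excludes sub-aging, where the lag is $o(t)$, and the extremal aging of \cite{G13}, where the ratio of the two times must diverge.
\end{remark}

\begin{remark}
The constants $\ep^{7/4}$ and $c\ep^6$ come from the method. The trap picture suggests that $q$ may be any positive number below the Edwards--Anderson plateau, and that $\Pi_N$ tends to one as $\theta\to0$. We do not prove this.
\end{remark}

To prove Theorem \ref{main} we check Conditions A and B with $\Delta=3\ep^2$, Condition 1 with $\beta_1>\beta_d$ independent of $\ep$, and Condition 2 with $b=b_p\ep^{3/2}$. We take $\beta_*=(\beta_d+\beta_1)/2$. Since $q^{p-1}\leq\ep^{7/2}$, the relations \eqref{scales} hold for small $\ep$, and Theorem \ref{aging} applies.

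We first study the stationary dynamics over bounded times, with an auxiliary field. Under the planted law let $o_a=ax+B_a$ for $a\geq0$, where $B$ is an independent Brownian motion in $\mathbb R^N$. Put
\[
\cH(y)=\beta H(y)+\ip{o_a,y},\qquad\xi(r)=\beta^2r^p+ar,\qquad W^a(y)=2^{-N}e^{\cH(y)-N\xi(1)/2}.
\]
The law of $x$ given $J$ and $(o_{a'})_{a'\leq a}$ is proportional to $W^a$. So the Glauber dynamics for $W^a$ started at $X_0=x$ is stationary under $\hP$. Its generator is
\[
Lf=\sum_i(m_i-x_i)\partial_if,\qquad m_i=\tanh\partial_i\cH .
\]
Let $\cC_N(t)=\hE R(X_0,X_t)$. These functions are non-negative, non-increasing and $1$-Lipschitz. We write $\cC$ for any subsequential limit, and $\|\partial f\|=\max_x|\partial f(x)|$. In the next two lemmas $\beta\le\beta_*$ and $a\ge0$ are arbitrary, and constants may depend on them.

\begin{lemma}\label{grad}
Let $J\in\cK$. Then $\|\partial P_tf\|\leq e^{Ct}\|\partial f\|$, and the variance of $f(X_t)$ given $X_0$ is at most $C_t\|\partial f\|^2$. If $\widetilde P$ is another Glauber semigroup, with local means $\widetilde m_i$, then
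\begin{equation}\label{duhamel}
|P_tf-\widetilde P_tf|\leq C_t\|\partial f\|\max_x|m(x)-\widetilde m(x)| .
\end{equation}
Moreover $R(X_s,X_{s'})-\cC_N(|s-s'|)\to0$ in $\hP$-probability, uniformly on bounded sets of times.
\end{lemma}

\begin{proof}
Let $w_i=(1-x_im_i)/2$ be the flip rates and $h_{ij}=\partial_i\partial_j\cH$. The discrete product rule gives
\[
\partial_jLf=L\partial_jf-\partial_jf+\sum_{i\neq j}\partial_jm_i\,(\partial_if-2x_j\partial_i\partial_jf).
\]
We have $\partial_jm_i=(1-m_i^2)(h_{ij}+O(h_{ij}^2))$, and the matrix $(h_{ij}^2)$ has bounded row and column sums. So $(\partial_jm_i)$ has bounded operator norm, and $|\partial_jm_i|\leq Cw_i|h_{ij}|$. For $f_t=P_tf$ it follows that
\begin{align*}
\Big(\frac d{dt}-L\Big)|\partial f_t|^2&\leq C|\partial f_t|^2+\sum_{i,j}w_i\Big(C|h_{ij}|\,|\partial_jf_t|\,|\partial_i\partial_jf_t|-4(\partial_i\partial_jf_t)^2\Big)\\
&\leq C|\partial f_t|^2 .
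\end{align*}
The maximum principle gives the first claim. The martingale $P_{t-s}f(X_s)$ gives the variance bound, and Duhamel's formula gives \eqref{duhamel}.

Take $f=R(x,\cdot)$, so that $\|\partial f\|=N^{-1/2}$. By \eqref{duhamel} and $\|A\|_{\rm op}\le C$, $P_tf(x)$ is a $C_tN^{-1/2}$-Lipschitz function of $(J,o_a)$ on $\{J\in\cK\}$. Gaussian concentration and symmetry give the last claim for fixed times. It is uniform because, with high probability, at most $2\kappa N$ clocks ring in each of finitely many intervals of length $\kappa$.
\end{proof}

The second lemma is a cavity argument carried out on the Dirichlet form.

\begin{lemma}\label{cavity}
The limit $r=\cC(\infty)$ satisfies $r\leq\psi(\xi'(r))$. If $a=0$ and $r=0$, then $\int_0^\infty\cC(t)\,dt<\infty$.
\end{lemma}

\begin{proof}
Write a configuration as $(x,\sigma)$, with $\sigma$ the last spin, and $\cH=\cH^c(x)+\sigma h(x)$. Before planting, $\cH^c$ and $h$ are independent Gaussian fields, and $h$ has covariance $\xi'(R)+O(1/N)$. Let $\E^c$ be the expectation under which $(x,\cH^c)$ has its planted marginal and $h$ is independent and not planted. Put
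\[
S_+=e^{-\Var h/2}\cosh h,\qquad S_-=e^{-\Var h/2}\sinh h,\qquad m=\tanh h .
\]
The planted law of $(x,\cH^c,h)$ has density $S_+\geq c$ with respect to $\E^c$, and $\sigma$ has conditional mean $m$.

Let $P^c$ and $\cE^c$ be the semigroup and the $\E^c$-averaged Dirichlet form of the Glauber dynamics for $\cH^c$. Removing the last spin changes the vector of local means by $O(1)$ on $\cK$. So by Lemma \ref{grad}, the overlaps of this dynamics also converge in probability to $\cC$.

For $\ell>0$ let $f=\one_\cK\,\ell(\ell-L)^{-1}\sigma$, and write $\cE$ for the averaged Dirichlet form. Then $|f|\leq1$, $\cE(f)\leq\ell$ and
\[
\int_0^\infty\ell e^{-\ell t}\cC_N(t)\,dt=2\hE[\sigma f]-\hE f^2-\cE(f)/\ell+o(1).
\]
Decompose $f=\bar f(x)+(\sigma-m)\partial_Nf$. We claim that $\cE^c(\bar f)\leq C\cE(f)$. Indeed, for $j<N$,
\[
\bar f(x^j)-\bar f(x)=\sum_\sigma\frac{1+\sigma m(x)}2\big(f(x^j,\sigma)-f(x,\sigma)\big)+\big(m(x^j)-m(x)\big)\partial_Nf(x^j).
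\]
The conductance between $(x,\sigma)$ and $(x^j,\sigma)$ is at least $c(1+\sigma m(x))$ times the cavity conductance. This controls the first term. For the second, $(m(x^j)-m(x))^2\leq C(1-m(x^j)^2)(\partial_jh)^2$ and $\sum_j(\partial_jh)^2\leq C$. Its contribution is thus at most $C\hE[(1-m^2)(\partial_Nf)^2]\leq C\cE(f)$, and the claim follows.

We also have $\hE f^2\geq\E^c[S_+\bar f^2]$ and
\[
2\hE[\sigma f]=2\E^c[S_-\bar f]+2\hE[(1-m^2)\partial_Nf]\leq2\E^c[S_-\bar f]+2\ell+\cE(f)/(2\ell).
\]
Altogether,
\begin{equation}\label{var}
\int_0^\infty\ell e^{-\ell t}\cC_N(t)\,dt\leq2\ell+\E^c\big[2S_-\bar f-S_+\bar f^2\big]-c\,\cE^c(\bar f)/\ell+o(1).
\end{equation}

Let $n=\tanh(P^c_\tau h)$ and $F=S_--S_+n$. Then $2S_-\bar f-S_+\bar f^2\leq S_+n^2+2F\bar f$, and
\[
\E^c[F\bar f]\leq\|P^c_\tau F\|_2+\|F\|_2\|\bar f-P^c_\tau\bar f\|_2\leq\|P^c_\tau F\|_2+C\sqrt{\tau\ell}.
\]
Now $\|P_\tau^cF\|_2^2=\E^c[F(X_0)F(X_{2\tau})]$ for the cavity dynamics. Given $\cH^c$ and the path, the values of $h$ and $P_\tau^ch$ at $X_0$ and $X_{2\tau}$ form a Gaussian vector. As $N\to\infty$, the variances of the two values of $h$ tend to $\xi'(1)$. By reversibility, every other entry of the covariance matrix tends to $\xi'(\cC(k\tau))$ for some $1\leq k\leq4$.

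Let $\tau\to\infty$ and $\gamma=\xi'(r)$. In the limit both values of $P_\tau^ch$ equal $\sqrt\gamma\zeta$, and the two values of $h$ are obtained by adding independent Gaussian variables. Then $\E[F|\zeta]=0$ and
\[
\E[S_+n^2]=e^{-\gamma/2}\E\big[\cosh(\sqrt\gamma\zeta)\tanh^2(\sqrt\gamma\zeta)\big]=\psi(\gamma).
\]
Letting $N\to\infty$, $\ell\to0$ and $\tau\to\infty$ in \eqref{var}, in this order, gives $r\leq\psi(\gamma)$.

For the second claim, use $S_+\geq c$ and maximize the right side of \eqref{var} over all $\bar f$. The two middle terms are at most $C\int_0^\infty\ell e^{-\ell t}\E^c[S_-P_t^cS_-]\,dt$. When $a=0$, this autocorrelation tends to $\sinh\xi'(\cC(t))\leq C\,\cC(t)^2$. Therefore
\[
\int_0^\infty e^{-\ell t}\cC(t)\,dt\leq2+C\int_0^\infty e^{-\ell t}\cC(t)^2\,dt .
\]
Since $\cC(t)\to0$, the left side stays bounded as $\ell\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
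We use the standard identities
\[
\psi(\gamma)=\E\tanh^2(\gamma+\sqrt\gamma\zeta)=1-e^{-\gamma/2}\E\sech(\sqrt\gamma\zeta),\qquad\psi'(\gamma)=\E\sech^4(\gamma+\sqrt\gamma\zeta).
\]
With $\gamma=\xi'(r)$, define the replica symmetric potential
\begin{equation}\label{F}
\cF_a(r)=\E\log\cosh(\gamma+\sqrt\gamma\zeta)-\frac\gamma2-\frac{r\gamma-\xi(r)}2,\qquad\cF_a'(r)=\frac{\xi''(r)}2\big(\psi(\gamma)-r\big).
\end{equation}

\medskip
\noindent{\bf Condition 1:} By \cite[Theorem 1]{LMLKZ17}, for every $\beta$,
\[
\lim_{N\to\infty}N^{-1}\hE_\beta\log Z_\beta=\sup_{r\geq0}\cF_0(r).
\]
That theorem omits the entries of $J$ with a repeated index. They change the left side by $O(1/N)$.

At $\beta=\beta_d$ we have $\cF_0'\leq0$, so $\cF_0$ is non-increasing. Since $p\geq3$, $\cF_0'<0$ on an interval $(0,r_0]$, uniformly for bounded $\beta$. Also $\cF_0'<0$ on $[1,\infty)$. By continuity on $[r_0,1]$, the supremum is still zero for some $\beta_1>\beta_d$.

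\medskip
\noindent{\bf Conditions A and B:} In Steps 1 and 2 the dynamics, $\pi$ and $W$ refer to the inverse temperature $\beta_0$, and $a=0$. It suffices to show that every subsequence has a further subsequence along which the conditions hold. So assume $\cC_N\to\cC$. As $\beta_0<\beta_d$, Lemma \ref{cavity} gives $\cC(\infty)=0$ and $\int\cC<\infty$. Let $\pp_{x,y}$ be the law of $J_0+\beta_0(\Phi(x)+\Phi(y))$. Its density with respect to $\pp$ is proportional to $W(x)W(y)$.

{\it Step 1.} We show that for every $\iota>0$ there are arbitrarily large $T$ such that, along a subsequence,
\begin{equation}\label{bridge}
\hE\,\KL\big({\rm Law}(J|X_0,X_T)\,\|\,\pp_{X_0,X_T}\big)\leq\iota N .
\end{equation}
Let $\tau=3^k$ and $T=3\tau$. The conditional mutual information $I(t)=I(X_0;X_t|J)$ is non-increasing and at most $N\log2$. Pass to a subsequence on which $(I(3^k)-I(3^{k+1}))/N$ has a limit $\iota_k$ for each $k$. Then $\sum_k\iota_k<\infty$, so $\liminf_kk\iota_k=0$.

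Describe the path by the clock rings and the resampled spins. For $u\in[\tau,2\tau]$, detailed balance shows that its likelihood is $W(X_0)W(X_T)/W(X_u)$ times the forward resampling probabilities on $[0,u]$ and the backward ones on $[u,T]$. Differentiate in $J$ and average over $u$. The log-density of ${\rm Law}(J|X_0,X_T)$ with respect to $\pp_{X_0,X_T}$ then has gradient
\begin{equation}\label{score}
\hE\Big[Y+\widetilde Y-\frac{\beta_0}\tau\int_\tau^{2\tau}\Phi(X_u)\,du\;\Big|\;J,X_0,X_T\Big].
\end{equation}
Here $Y$ is a sum over the rings in $[0,2\tau]$. A ring at time $s$ and site $i$ with outcome $\sigma$ contributes $\beta_0\min(1,2-s/\tau)(\sigma-m_i)\partial_i\Phi(X_s)$. The term $\widetilde Y$ is the same functional of the reversed path. By the Gaussian logarithmic Sobolev inequality \cite{Gro75}, it suffices to show that the mean square of \eqref{score} is a small multiple of $N$. For the integral term this follows from Jensen's inequality and $\cC(\infty)=0$. By reversibility it remains to treat $Y$.

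Finite differences of $NR^p$ give
\begin{equation}\label{gram}
|\ip{\partial_i\Phi(x),\partial_j\Phi(y)}|\leq C\big(|R(x,y)|+1/N\big)\big(\one\{i=j\}+1/N\big).
\end{equation}
Write $Y=Y_1+Y_2$, where $Y_1$ keeps the first $k$ rings of each site in each unit time interval. If $d_i$ rings of site $i$ are dropped, then $|Y_2|^2\leq C\sum_id_i^2$ by \eqref{gram}. So $\hE|Y_2|^2\leq CN9^k/k!$.

Let $\Gamma$ be the operator norm of the Gram matrix of the vectors $\partial_i\Phi(X_s)$ over the kept rings. Bounding it by row sums gives $\Gamma\leq Ck\tau$ always. By Lemma \ref{grad} and $\int\cC<\infty$, we also have $\Gamma\leq Ck$ with probability tending to one. Given $J$ and $X_0$, Hoeffding's lemma shows that $\exp(\ip{w,Y_1}-\beta_0^2|w|^2\Gamma/2)$ has mean at most one for every tensor $w$.

Let $E$ be the relative entropy of the path on $[0,2\tau]$ given $(J,X_0,X_T)$, with respect to its law given $(J,X_0)$. The entropy inequality, optimized over $w$, gives
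\[
\big|\hE[Y_1|J,X_0,X_T]\big|^2\leq2\beta_0^2\,E\;\hE[\Gamma|J,X_0,X_T].
\]
By the Markov property $\hE E=I(\tau)-I(3\tau)$. Also $E\leq-\log P_T(X_0,X_T)$, so $E/N$ is uniformly integrable. The mean of the left side is therefore at most $Ck\iota_kN+o(N)$. A suitable large $k$ gives \eqref{bridge}.

{\it Step 2.} Fix a small $\kappa>0$, then $\iota$ much smaller than $\kappa^4$, and $T$ as in Step 1 with $\cC(T)<\iota$. Call a path on $[0,T]$ {\it tame} if it makes at most $2TN$ jumps and stays in the shell $\{|H-\beta_0N|\leq\kappa N\}$. Let $P^\circ(x,y)$ be the probability of going from $x$ to $y$ along a tame path, and
\[
\cA_{x,y}=\{J:P^\circ(x,y)\geq\pi(y)/N\}.
\]
Under $\hP$ each $H(X_s)$ is Gaussian with mean $\beta_0N$ and variance $N$. So the path is tame with probability tending to one. The probability that it is tame and $J\notin\cA_{X_0,X_T}$ is at most $1/N$.

By Markov's inequality there is a pair $(x,y)$, with overlap $u$ satisfying $|u|\leq\iota$, for which ${\rm Law}(J|x,y)$ gives $\cA_{x,y}$ mass at least $1/2$ and has relative entropy at most $2\iota N$. Hence $\pp_{x,y}(\cA_{x,y})\geq e^{-5\iota N}$. By symmetry this holds for all pairs with overlap $u$.

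Let $\rho=1-\kappa$. Call such a pair {\it bad} for $J$ if the step from $J$, translated by $\beta_0(\Phi(x)+\Phi(y))$, lands in $\cA_{x,y}$ with probability less than $e^{-\kappa N}$. By \eqref{borell}, the pair is bad with $\pp_{x,y}$-probability at most $e^{-\kappa^2N+5\iota N}$. Since $\E W^{\otimes2}(R=u)\leq e^{C\iota N}$, Lemma \ref{RS}(i) shows that with high probability the bad pairs have $\pi^{\otimes2}$-mass at most $e^{-\kappa^2N/2}$.

If $J,J''\in\cK$ then $\max|H'-H|\leq C\sqrt\kappa N$. So by \eqref{recenter}, for $J\in\cK$ and a pair with overlap $u$ that is not bad,
\[
\pi(x)\pi(y)\leq e^{C\sqrt\kappa N}\,\E\big[\one_\cK(J'')\,\pi'(x)P^{\circ\prime}(x,y)\,\big|\,J\big].
\]
Let $\cE^\circ$ be the part of the Dirichlet form at $\beta_0$ carried by the edges in $\{|H-\beta_0N|\leq C\sqrt\kappa N\}$. Along a tame path, $(f(x)-f(y))^2$ is at most $2TN$ times the sum of the squared increments of $f$. Using the stationarity of $\pi'$, we get
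\begin{equation}\label{pairs}
\sum_{R(x,y)=u,\ \text{not bad}}\pi(x)\pi(y)(f(x)-f(y))^2\leq e^{C\sqrt\kappa N}\cE^\circ(f)\qquad\text{for all }f.
\end{equation}

{\it Step 3.} By Lemma \ref{RS}, with high probability all but $o(1)$ of the mass of $\pi_{\beta_0}^{\otimes2}$ lies on pairs $(x,y)$ in the shell with $|R(x,y)|\leq\iota$. For such a pair, flip at most $\iota N$ spins of $y$ to get $\tilde y$ with $R(x,\tilde y)=u$. A Hamming ball of radius $\iota N$ has at most $e^{\sqrt\iota N}$ points, and $H$ varies on it by at most $C\sqrt\iota N$. So the pairs for which $(x,\tilde y)$ is bad have mass at most $e^{C\sqrt\iota N-\kappa^2N/2}=o(1)$. For the same reason, summing along geodesics shows that the terms $(f(y)-f(\tilde y))^2$ contribute at most $e^{C\sqrt\iota N}\cE^\circ(f)$. Hence the bound \eqref{pairs} holds for the sum over a set $\mathcal P$ of pairs with mass $1-o(1)$.

Let $\nu$ be $\pi_{\beta_0}$ conditioned on the points $x$ of the shell with $\pi_{\beta_0}(y:(x,y)\in\mathcal P)\geq3/4$. These have mass $1-o(1)$, and any two of them have common partners of mass at least $1/2$. Therefore $\Var_\nu(f)\leq e^{C\sqrt\kappa N}\cE^\circ(f)$. Finally, by Lemma \ref{RS}(i),
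\[
\pi_{\beta_0}/\pi_\beta\leq\exp\big(N(\beta-\beta_0)^2/2+C\sqrt\kappa N\big)\qquad\text{on }\{|H-\beta_0N|\leq C\sqrt\kappa N\}.
\]
The same bound holds for the ratio of the conductances. Since $(\beta-\beta_0)^2/2\leq2\ep^2$, a small $\kappa$ gives Conditions A and B with $\Delta=3\ep^2$.

\medskip
\noindent{\bf Condition 2:} We return to $\beta=\beta_d+\ep$ and first describe $\cF_a$. Let $r_d$ be a minimizer in \eqref{betad}. At $\gamma=\psi^{-1}(r_d)$ we have $\psi=(p-1)\gamma\psi'$. The Gaussian Poincar\'e inequality for $\tanh(\gamma+\sqrt\gamma\zeta)$ gives $\psi(1-\psi)\leq\gamma\psi'$. Hence
\[
r_d\geq(p-2)/(p-1)\geq1/2 .
\]
Put $\alpha(r)=\psi^{-1}(r)-p\beta^2r^{p-1}$, so that $\alpha(r_d)<0$. The sign of $\alpha'(r)$ is that of
\[
1-p(p-1)\beta^2\cdot r^{p-2}(1-r)\cdot\frac{\psi'}{1-\psi}\big(\psi^{-1}(r)\big).
\]
The factor $r^{p-2}(1-r)$ decreases on $[r_d,1)$. So does the last factor, because $\sech$ is a characteristic function and so $1-\psi$ is log-convex. Thus $\alpha'$ changes sign at most once on $[r_d,1)$, from negative to positive.

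It follows that for each $a\geq0$ there is a unique $r_a\in(r_d,1)$ with $\alpha(r_a)=a$, and it is smooth in $a$. By \eqref{F}, $\cF_a$ is strictly increasing on $[r_d,r_a]$. By Lemma \ref{cavity}, $\cC(\infty)\leq r_a$. Near $r_d$ we have $\psi(p\beta^2r^{p-1})-r\geq c\ep-C(r-r_d)^2$. Writing $r_0$ from now on for $r_a$ at $a=0$, we obtain a constant $b_p>0$ with
\begin{equation}\label{barrier}
\cF_0(r_0)-\cF_0(r_d)\geq4b_p\ep^{3/2}.
\end{equation}

{\it Step 1: the volume explored by the dynamics.} We claim that for $a\geq0$, $\kappa>0$ and all large $T$, the event
\begin{equation}\label{volume}
P_T(X_T,X_0)\leq e^{-N(\cF_a(r_a)-\kappa)}W^a(X_0)
\end{equation}
has $\hP$-probability bounded below as $N\to\infty$.

Write $x=X_0$. The sum $\sum_iI(x_i;X_{T'}\,|\,(x_j)_{j\neq i},J,o_a)$ is at most $-\frac d{dT'}I(x;X_{T'}|J,o_a)$, because the entropy of a density $u$ in one spin is at most the covariance of $u$ and $\log u$ in that spin. So this sum is at most $N/T$ for some $T'\leq T$. For $a'\geq a$, it does not increase if we also condition on $o_{a'}$, since $o_{a'}-o_a$ is independent of $(J,o_a,X_{T'})$ given $x$.

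Let $\mu$ be the law of $x$ given $(J,o_a,o_{a'},X_{T'})$ and let $w=\mu(\hat x)$. Let $\widetilde m_i$ be the mean of $x_i$ under $\mu$ given the other spins. Let $m_i$ and $P^{a'}$ be the local means and the semigroup for the field $o_{a'}$. Pinsker's inequality gives $\hE|m-\widetilde m|^2\leq2N/T$. For $f(y)=\ip{w,\hat y}$,
\[
\frac d{ds}\mu(P_s^{a'}f)=\mu\Big(\sum_i(m_i-\widetilde m_i)\partial_iP_s^{a'}f\Big).
\]
By Lemma \ref{grad} and Cauchy--Schwarz,
\[
\hE|w|^2\leq\big(\hE|w|^2\;\cC_N^{a'}(2s)\big)^{1/2}+C_sT^{-1/2}+o(1).
\]
Every subsequential limit of $\cC_N^{a'}$ has $\cC(\infty)\leq r_{a'}$, so $\lim_s\limsup_N\cC_N^{a'}(s)\leq r_{a'}$. Therefore $\limsup_T\limsup_N\hE|w|^2\leq r_{a'}$.

By the identity of Guo, Shamai and Verd\'u \cite{GSV05}, the entropy of $x$ given $(J,o_a,X_{T'})$ equals $\frac N2\int_a^\infty(1-\hE|w|^2)\,da'$. This entropy increases with $T'$. By Fatou's lemma, as $N\to\infty$ and then $T\to\infty$, the entropy per spin of $x$ given $(J,o_a,X_T)$ is at least
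\[
\frac12\int_a^\infty(1-r_{a'})\,da'=\log2-\frac{\xi(1)}2+\cF_a(r_a).
\]
The equality holds because both sides have the same derivative in $a$ and vanish at infinity. Now $\hE\log W^a(x)=N(\xi(1)/2-\log2)$. So $N^{-1}\log(P_T(X_T,X_0)/W^a(X_0))$ has mean at most $-\cF_a(r_a)+\kappa/2$. Its negative part has a bounded second moment, since $P_T(X_T,X_0)<2^{-N}e^{-u}$ has probability at most $e^{-u}$. The claim follows.

{\it Step 2: the weight of a band.} For $r\in[1/2,1]$ and small $\kappa>0$, with $\hP$-probability tending to one,
\begin{equation}\label{band}
W^a\big(y:|R(x,y)-r|\leq\kappa\big)\leq e^{N(\cF_a(r)+C\kappa)},
\end{equation}
where $C$ may depend on $a$. Indeed $\cH(y)=\cH_0(y)+N\xi(R(x,y))$, with $\cH_0$ centered of covariance $N\xi(R)$. Let $\gamma=\xi'(r)$. Two points of the band have overlap at least $-2\kappa\geq-r$, and $\xi$ lies above its tangent at $r$ on $[-r,1]$. Gaussian interpolation between $\cH_0$ and $\sqrt\gamma\sum_i\zeta_iy_i$, as in \cite{Gue03}, therefore gives
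\[
\E\log\sum_{\rm band}e^{\cH_0(y)}\leq\E\log\sum_{\rm band}e^{\sqrt\gamma\sum_i\zeta_iy_i}+\frac N2\big(\xi(1)-\xi(r)-(1-r)\gamma\big).
\]
Bound the indicator of the band by $e^{\gamma N(R(x,y)-r+\kappa)}$ and sum over all $y$. This gives \eqref{band} for the mean of the logarithm, and Gaussian concentration finishes the proof.

By stationarity, \eqref{band} also holds around $X_T$. Given $X_T$ and the disorder, $X_0$ has law $P_T(X_T,\cdot)$. If $\cC(\infty)\in[r_d,r_a)$, then \eqref{band} at $r=\cC(\infty)$ shows that \eqref{volume} has vanishing probability for small $\kappa$ and large $T$. This contradicts Step 1. Hence
\begin{equation}\label{gap}
\cC(\infty)\geq r_d\quad\text{implies}\quad\cC(\infty)=r_a .
\end{equation}

{\it Step 3: trapping.} Call $a$ {\it frozen} if $\cC(\infty)=r_a$ for every subsequential limit. Every large $a$ is frozen. This follows from \eqref{gap} and $\cC_N(t)\geq\hE|\hE[\hat x|o_a]|^2=\psi(a)$.

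Let $a$ be frozen, $r\in[r_d,r_a)$ and $B=\cF_a(r_a)-\cF_a(r)$. Let $a'\geq0$ satisfy $0\le a-a'\leq c\min(1,B^2)$, with $c$ a small universal constant. With high probability $|\log(W^a/W^{a'})|\leq BN/10$ everywhere. Let $X^{a'}$ be a conditionally independent dynamics with field $o_{a'}$, started from $X_0$. For small $\kappa$ and large $T$, consider the event on which this comparison holds, \eqref{volume} holds, \eqref{band} holds around $X_T$, and $R(X_0,X_T)>r$. Its probability is bounded below.

Condition on $X_T$ and the disorder. On the above event, the law of $X_0$ is dominated by $e^{-N(\cF_a(r_a)-\kappa-B/10)}W^{a'}$, which is stationary for $X^{a'}$. To leave $\{R(\cdot,X_T)>r\}$, a clock must ring while $X^{a'}$ is in the band. So the probability that the event occurs and $X^{a'}$ leaves before time $e^{BN/2}$ is at most
\begin{equation}\label{trapped}
Ne^{BN/2}\,e^{-N(B-C\kappa-B/5)}\longrightarrow0 .
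\end{equation}

We deduce that $a'$ is frozen. By Lemma \ref{grad}, for fixed $s$ the overlap $R(X^{a'}_s,X_T)$ is close in probability to the inner product of the two conditional means given $X_0$ and the disorder. This is at most $(\cC_N^{a'}(2s)\,\cC_N^a(2T))^{1/2}+o(1)$ in probability. By \eqref{trapped} it exceeds $r-o(1)$ with probability bounded below. So every limit for the field $o_{a'}$ has $\cC(\infty)\geq r^2/r_a$. Choosing $r^2=r_a(r_a+r_d)/2$ and using \eqref{gap}, we see that $a'$ is frozen. For this choice $B$ is positive and continuous in $a$. So finitely many steps show that $a=0$ is frozen.

Finally, apply \eqref{trapped} with $a=a'=0$ and $r=r_d\geq1/2$, and put $b=b_p\ep^{3/2}$. By \eqref{barrier}, $2b\leq B/2$. So with probability bounded below, $\ip{M(X_0),\hat X_T}\geq1/2-o(1)$. This is Condition 2, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

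\bibitem{AC98} M. Aizenman and P. Contucci. On the stability of the quenched state in mean-field spin-glass models. {\it J. Stat. Phys.} 92, 1998.

\bibitem{AES25} A. Auffinger, A. El Alaoui and M. Sellke. On the discontinuous breaking of replica symmetry and shattering in mean-field spin glasses. arXiv:2506.02238.

\bibitem{BBC08} G. Ben Arous, A. Bovier and J. \v{C}ern\'y. Universality of the REM for dynamics of mean-field spin glasses. {\it Comm. Math. Phys.} 282, 2008.

\bibitem{BBG03} G. Ben Arous, A. Bovier and V. Gayrard. Glauber dynamics of the random energy model II. Aging below the critical temperature. {\it Comm. Math. Phys.} 236, 2003.

\bibitem{BC08} G. Ben Arous and J. \v{C}ern\'y. The arcsine law as a universal aging scheme for trap models. {\it Comm. Pure Appl. Math.} 61, 2008.

\bibitem{BDG01} G. Ben Arous, A. Dembo and A. Guionnet. Aging of spherical spin glasses. {\it Probab. Theory Related Fields} 120, 2001.

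\bibitem{BG12} G. Ben Arous and O. G\"un. Universality and extremal aging for dynamics of spin glasses on subexponential time scales. {\it Comm. Pure Appl. Math.} 65, 2012.

\bibitem{Bor82} C. Borell. Positivity improving operators and hypercontractivity. {\it Math. Z.} 180, 1982.

\bibitem{Bou92} J.-P. Bouchaud. Weak ergodicity breaking and aging in disordered systems. {\it J. Phys. I France} 2, 1992.

\bibitem{BG13} A. Bovier and V. Gayrard. Convergence of clock processes in random environments and ageing in the $p$-spin SK model. {\it Ann. Probab.} 41, 2013.

\bibitem{BGS13} A. Bovier, V. Gayrard and A. \v{S}vejda. Convergence to extremal processes in random environments and extremal ageing in SK models. {\it Probab. Theory Related Fields} 157, 2013.

\bibitem{CW17} J. \v{C}ern\'y and T. Wassmer. Aging of the Metropolis dynamics on the random energy model. {\it Probab. Theory Related Fields} 167, 2017.

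\bibitem{ElA26} A. El Alaoui. Near-optimal shattering in the Ising pure $p$-spin and rarity of solutions returned by stable algorithms. {\it Stochastic Process. Appl.} 192, 2026.

\bibitem{EMS25} A. El Alaoui, A. Montanari and M. Sellke. Shattering in pure spherical spin glasses. {\it Comm. Math. Phys.} 406, 2025.

\bibitem{FP95} S. Franz and G. Parisi. Recipes for metastable states in spin glasses. {\it J. Phys. I France} 5, 1995.

\bibitem{GJK25} D. Gamarnik, A. Jagannath and E. C. K{\i}z{\i}lda\u{g}. Shattering in the Ising $p$-spin glass model. {\it Probab. Theory Related Fields} 193, 2025.

\bibitem{Gay19} V. Gayrard. Aging in Metropolis dynamics of the REM: a proof. {\it Probab. Theory Related Fields} 174, 2019.

\bibitem{Gro75} L. Gross. Logarithmic Sobolev inequalities. {\it Amer. J. Math.} 97, 1975.

\bibitem{Gue03} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. {\it Comm. Math. Phys.} 233, 2003.

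\bibitem{G13} O. G\"un. Extremal aging for trap models. arXiv preprint, December 2013.

\bibitem{GSV05} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. {\it IEEE Trans. Inform. Theory} 51, 2005.

\bibitem{HMRW25} B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. {\it Proc. STOC}, 2025.

\bibitem{KT87} T. R. Kirkpatrick and D. Thirumalai. $p$-spin-interaction spin-glass models: connections with the structural glass problem. {\it Phys. Rev. B} 36, 1987.

\bibitem{KW26} A. Kouraich and S. Warzel. Lower bound on the mixing time of $p$-spin glasses. arXiv:2605.14681.

\bibitem{LMLKZ17} T. Lesieur, L. Miolane, M. Lelarge, F. Krzakala and L. Zdeborov\'a. Statistical and computational phase transitions in spiked tensor estimation. {\it Proc. ISIT}, 2017. arXiv:1701.08010.

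\bibitem{LMRRW24} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. {\it Proc. FOCS}, 2024.

\bibitem{MM15} P. Mathieu and J.-C. Mourrat. Aging of asymmetric dynamics on the random energy model. {\it Probab. Theory Related Fields} 161, 2015.

\bibitem{OAI26} OpenAI. Universality of critical quench autocorrelations in the Sherrington--Kirkpatrick model. Preprint, github.com/openai/math, 2026.

\bibitem{SC19} D. A. Stariolo and L. F. Cugliandolo. Activated dynamics of the Ising $p$-spin disordered model with finite number of variables. arXiv:1904.10731.

\end{thebibliography}
\end{document}
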